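\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thm-restate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pb}{\bar p}
\newcommand{\Bdel}{B^{\mathrm{del}}}
\newcommand{\Bins}{B^{\mathrm{ins}}}
\newcommand{\Cins}{C_{\mathrm{ins}}}
\newcommand{\Cdel}{C_{\mathrm{del}}}
\newcommand{\Ains}{A_{\mathrm{ins}}}
\newcommand{\Adel}{A_{\mathrm{del}}}
\allowdisplaybreaks

\title{The Deletion and Insertion List-Decoding Capacities\\ over Every Alphabet}
\author{Claude}
\date{Autonomous unpublished manuscript}

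\begin{document}

\maketitle

\begin{abstract}
The list-decoding capacity of an error model is the highest rate compatible with lists of polynomial size. Con, Doron, and Ribeiro recently found this capacity for binary codes subject to insertions. For deletions it has remained unknown, even for binary codes.

We determine both capacities over every alphabet. If the alphabet has size $q$ and $h_q$ is the $q$-ary entropy function, then the capacities for a fraction $\delta\le 1-1/q$ of deletions and for a fraction $\gamma\le q-1$ of insertions are, respectively,
\[
1-h_q(\delta)\qquad\text{and}\qquad (1+\gamma)\Bigl(1-h_q\Bigl(\frac{\gamma}{1+\gamma}\Bigr)\Bigr).
\]
In both models we also find the size of the largest code up to a constant factor, for all list sizes between the block length $n$ and a small exponential in $n$.

The main new tool is a sphere-packing bound: a code with list size $L$ against $t$ deletions has at most $Lq^n/\bigl(\binom{n-1}{t}(q-1)^t\bigr)$ codewords. The case $L=1$ improves Yasunaga's upper bound on the rate of uniquely decodable deletion codes.
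\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Volume arguments settle the capacity of list-decoding from substitutions, because all Hamming balls of a given radius have the same size. They do not do so for synchronization errors. The number of subsequences of a string can be anything from one to exponentially many, and a code may try to exploit this by favoring atypical strings. This irregularity is one reason why optimal rates for insertions and deletions have been hard to find. The surveys~\cite{CR21,HS21} give background.

This paper concerns list-decoding over an alphabet $\Sigma$ of fixed size $q\ge2$. A code $\cC\subseteq\Sigma^n$ has rate $\frac1n\log_q|\cC|$. It is \emph{$(\gamma,\delta,L)$-list-decodable} if no string can be reached from more than $L$ codewords by at most $\gamma n$ insertions and at most $\delta n$ deletions. The capacity $C(\gamma,\delta)$ is the supremum of the rates that such codes attain for all large $n$, with $L$ polynomial in $n$. Our main interest is in
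\[
\Cins(\gamma)=C(\gamma,0)\qquad\text{and}\qquad\Cdel(\delta)=C(0,\delta).
\]
We write $\Ains(n,\gamma,L)$ and $\Adel(n,\delta,L)$ for the largest code sizes in these two models, and
\[
h_q(\theta)=\theta\log_q(q-1)-\theta\log_q\theta-(1-\theta)\log_q(1-\theta).
\]

\paragraph{Prior work on the two capacities.}
For deletions, Guruswami and Wang~\cite{GW17} constructed binary list-decodable codes of positive rate for every $\delta<1/2$. Haeupler, Shahrasbi, and Sudan~\cite{HSS18} showed that uniformly random codes give
\begin{equation}\label{eq:prior-del}
\Cdel(\delta)\ge 1-h_q(\delta)\qquad(0\le\delta\le1-1/q).
\end{equation}
They also proved an upper bound, which is $1-2\delta$ when $q=2$. Con, Doron, and Ribeiro~\cite[Theorems 1.2--1.4]{CDR26} added three results for $q=2$. They bounded $\Cdel(\delta)$ by the Shannon capacity of the binary deletion channel (see~\cite{Pap26} for recent estimates of the latter). They showed that $\Cdel(\delta)=1-h_2(\delta)+o(\delta)$ as $\delta\to0$. They also proved that sampling codewords from a symmetric two-state Markov chain cannot improve~\eqref{eq:prior-del}. These results do not determine $\Cdel(\delta)$ at any $\delta\in(0,1/2)$. At $\delta=1/2-\eta$ with $\eta$ small, the lower bound has order $\eta^2$ and the upper bound has order $\eta$.

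For insertions, the averaging argument of~\cite{HSS18} gives
\begin{equation}\label{eq:prior-ins}
\Cins(\gamma)\le(1+\gamma)\Bigl(1-h_q\Bigl(\frac{\gamma}{1+\gamma}\Bigr)\Bigr)\qquad(0\le\gamma\le q-1).
\end{equation}
Guruswami, Haeupler, and Shahrasbi~\cite{GHS21} proved that the capacity is positive for all $\gamma<q-1$. The main theorem of~\cite{CDR26} is that~\eqref{eq:prior-ins} is an equality for $q=2$, and that codes sampled from a Markov chain come within $\eps$ of it with list size $O(1/\eps)$.

\subsection{Our contributions}

We extend the main theorem of~\cite{CDR26} from insertions to deletions, from the binary alphabet to all alphabets, and from the optimal rate to the optimal code size up to a constant factor. Throughout, implied constants may depend on $q$, $\gamma$ and $\delta$, but not on $n$, $L$ or $\eps$.

\subsubsection{Exact capacity of list-decoding from deletions}

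Our main result is that no code beats~\eqref{eq:prior-del}.

\begin{restatable}[Deletions; see Section~\ref{sec:del}]{theorem}{thmdel}\label{thm:del}
For every $q\ge2$ and $0<\delta<1-1/q$,
\[
\Cdel(\delta)=1-h_q(\delta).
\]
Moreover, there is $c=c(q,\delta)>0$ such that the following hold for each $\eps\in(0,\Cdel(\delta))$ and all large $n$.
\begin{enumerate}
\item[(a)] Some code of rate at least $\Cdel(\delta)-\eps$ is $(0,\delta,\lfloor1/\eps\rfloor)$-list-decodable.
\item[(b)] $\Adel(n,\delta,L)=O\bigl(L\sqrt n\,q^{\Cdel(\delta)n}\bigr)$ for all $L\ge1$.
\item[(c)] $\Adel(n,\delta,L)=\Theta\bigl(L\sqrt n\,q^{\Cdel(\delta)n}\bigr)$ for $n\le L\le q^{cn}$.
\end{enumerate}
\end{restatable}

Part (a) is the known random coding bound, and the new content is the converse (b). It says that a code of rate $1-h_q(\delta)+\eps$ has list size $\Omega(q^{\eps n}/\sqrt n)$. By monotonicity, $\Cdel(\delta)=0$ for $\delta\ge1-1/q$. The converse comes from a bound that holds at every block length.

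\begin{restatable}[Sphere-packing bound for deletions]{theorem}{thmpack}\label{thm:pack}
Let $1\le t<n$ and $\cC\subseteq\Sigma^n$. If each string of length $n-t$ is a subsequence of at most $L$ codewords, then
\[
|\cC|\;\le\;L\cdot\frac{q\sum_{i=t}^{n-1}\binom{n-1}{i}(q-1)^i}{\binom{n-1}{t}(q-1)^t}\;\le\;\frac{L\,q^n}{\binom{n-1}{t}(q-1)^t}.
\]
\end{restatable}

For $t=L=1$ this is the bound $\frac{q^n-q}{(q-1)(n-1)}$ of Kulkarni and Kiyavash~\cite{KK13}. For $L=1$ and $t=\lfloor\delta n\rfloor$ with $\delta<1-1/q$, it shows that codes \emph{uniquely} decodable from a $\delta$-fraction of deletions have rate at most $1-h_q(\delta)+o(1)$. This improves Yasunaga's bound $(1-h_q(\delta))/(1-\delta)$~\cite{Yas24}. Since $1-h_q(\delta)$ is the Gilbert--Varshamov rate for relative Hamming distance $\delta$, no argument using only that such codes have Hamming distance greater than $t$ can give a smaller rate.

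Here is the idea of the proof. Let $r(y)$ be the number of runs of $y$, and write $y\preceq x$ if $y$ is a subsequence of $x$. For every string $x$ and every $p\in(0,1)$,
\begin{equation}\label{eq:identity}
\sum_{y\preceq x}p^{r(y)}(1-p)^{|x|-|y|}=1,
\end{equation}
where each distinct subsequence is counted once. The summands are the output probabilities of a simple random deletion process. Thus a string with few subsequences compensates by having subsequences with few runs.

The difficulty is that~\eqref{eq:identity} mixes all lengths, and the length that dominates depends on $x$. We handle this by letting $p$ vary. As $p$ goes from $0$ to $1$, the number of deletions goes from $|x|$ to $0$. We prove a differential inequality which says that it cannot pass the value $t$ too quickly. Integrating over $p$ gives
\begin{equation}\label{eq:cover-intro}
\sum_{y\preceq x,\ |y|=|x|-t}\binom{r(y)+t-1}{t}^{-1}\ge1,
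\end{equation}
and Theorem~\ref{thm:pack} follows by summing over the codewords.

Two ingredients here come from earlier work. For binary strings, \eqref{eq:identity} is implicit in the proof of~\cite[Lemma 3.2]{CDR26}: the bound on a moment-generating function obtained there is in fact an equality, and it can be rearranged into~\eqref{eq:identity}. That computation was our starting point. The method of bounding deletion codes by placing weights on received words is due to Kulkarni and Kiyavash~\cite{KK13}, and was developed further in~\cite{FVY15,CK16}.

\subsubsection{Exact capacity of list-decoding from insertions}

The same random process shows that~\eqref{eq:prior-ins} is tight for every alphabet.

\begin{restatable}[Insertions; see Section~\ref{sec:ins}]{theorem}{thmins}\label{thm:ins}
For every $q\ge2$ and $0<\gamma<q-1$,
\[
\Cins(\gamma)=(1+\gamma)\Bigl(1-h_q\Bigl(\frac{\gamma}{1+\gamma}\Bigr)\Bigr).
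\]
Moreover, there is $c=c(q,\gamma)>0$ such that the following hold for each $\eps\in(0,\Cins(\gamma))$ and all large $n$.
\begin{enumerate}
\item[(a)] Some code of rate at least $\Cins(\gamma)-\eps$ is $(\gamma,0,\lfloor(1+\gamma)/\eps\rfloor)$-list-decodable.
\item[(b)] $\Ains(n,\gamma,L)=O\bigl(L\sqrt n\,q^{\Cins(\gamma)n}\bigr)$ for all $L\ge1$.
\item[(c)] $\Ains(n,\gamma,L)=\Theta\bigl(L\sqrt n\,q^{\Cins(\gamma)n}\bigr)$ for $n\le L\le q^{cn}$.
\end{enumerate}
\end{restatable}

This time the converse (b) is known~\cite{HSS18}. Part (a) for $q=2$ is~\cite[Theorem 1.1]{CDR26}, and we take from that paper the idea of using a Markov source. Part (c) sharpens their theorem even for $q=2$. It rests on an anticoncentration estimate that improves their key lemma by a factor of order $\sqrt n$.

\subsubsection{List-decoding from both kinds of errors}

The two arguments combine to give bounds when insertions and deletions occur together.

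\begin{restatable}[Mixed errors; see Section~\ref{sec:mixed}]{theorem}{thmmixed}\label{thm:mixed}
Let $\gamma,\delta>0$ be such that $\theta=\frac{\gamma+\delta}{1+\gamma}<1-\frac1q$. Then
\[
\Cins(\gamma)+\Cdel(\delta)-1\;\le\;C(\gamma,\delta)\;\le\;(1+\gamma)\bigl(1-h_q(\theta)\bigr).
\]
\end{restatable}

The two bounds meet as $\gamma\to0$ or $\delta\to0$. For $q=2$, the upper bound reaches zero on the line $\gamma+2\delta=1$, which is the exact zero-rate threshold~\cite{GHS21}. We do not determine $C(\gamma,\delta)$ when both arguments are positive. We also leave open the construction of explicit codes approaching either capacity.

\subsection{Additional related work}

Earlier rate bounds for mixed errors are due to Haeupler and Shahrasbi~\cite{HS22}, and Johnson-type bounds appear in~\cite{Wac18,HY20,Yan26}. As reported in~\cite{CDR26}, Kiah, Wei, and Zeng~\cite{KWZ26} used the binary Markov analysis to improve rate lower bounds for insertions at a fixed list size. We make no attempt to optimize the constants in our $O(1/\eps)$ list sizes.

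Another line of work keeps the number $t$ of deletions fixed. There, the upper bound of order $q^n/n^t$ for unique decoding goes back to Levenshtein~\cite{Lev66}, and Cullina and Kiyavash~\cite{CK14} improved its leading constant for $t>q$. Theorem~\ref{thm:pack} does not improve their constant. For fixed $t$, Lin~\cite{Lin26} showed that the largest binary code with list size $L$ has $\Theta_t(L2^n/n^t)$ codewords when $\Omega(t\log n)\le L\le n^t$. Theorem~\ref{thm:del}(c) is an analogue for linearly many deletions. Covering codes for deletions were studied in~\cite{LRSY21,XSG26}, mainly for fixed radius. Remark~\ref{rem:cover} gives their optimal rate for linear radius.

\subsection{AI usage declaration}

The proofs and text of this paper were produced by an AI model. Results and ideas drawn from earlier work are attributed where they appear.

\section{Preliminaries}

\subsection{Basic notation}

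The length of a string $x$ is $|x|$, and concatenation is written by juxtaposition. A \emph{run} is a maximal block of consecutive equal symbols. The empty string has no runs. Deleting a symbol never increases the number of runs, so $y\preceq x$ implies $r(y)\le r(x)$. For $0\le j<k$,
\begin{equation}\label{eq:runs}
\bigl|\{y\in\Sigma^k:r(y)=j+1\}\bigr|=q\binom{k-1}{j}(q-1)^j.
\end{equation}
We abbreviate $\pb=1-p$. The bracket $[a\ne b]$ equals $1$ if $a\neq b$ and $0$ otherwise.

\subsection{Deletion and insertion balls}

Let $\Bdel_t(x)$ be the set of subsequences of $x$ of length $|x|-t$. Let $\Bins_t(x)$ be the set of strings over $\Sigma$ of length $|x|+t$ that contain $x$ as a subsequence. Put $V(m,t)=\sum_{i=0}^t\binom mi(q-1)^i$.

\begin{lemma}[{\cite[Lemma 1]{CS75}}]\label{lem:ball}
Every string $x$ over $\Sigma$ satisfies $|\Bins_t(x)|=V(|x|+t,t)$.
\end{lemma}

We use the following standard estimate. If $\theta\in(0,1-1/q)$ is fixed and $t=\theta m+O(1)$, then
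\begin{equation}\label{eq:stirling}
\binom mt(q-1)^t=\Theta\Bigl(\frac{q^{h_q(\theta)m}}{\sqrt m}\Bigr)
\qquad\text{and}\qquad
V(m,t)=\Theta\Bigl(\frac{q^{h_q(\theta)m}}{\sqrt m}\Bigr).
\end{equation}
The first statement is Stirling's formula. The second follows because the terms of $V(m,t)$ decay geometrically as $i$ decreases from $t$.

Given $n,\gamma,\delta$, set $s=\lfloor\gamma n\rfloor$ and $t=\lfloor\delta n\rfloor$. For $y\in\Sigma^{n-t+s}$ define
\[
\Lambda(y)=\bigcup_{z\in\Bdel_s(y)}\Bins_t(z).
\]
This is the set of $x\in\Sigma^n$ that have a common subsequence of length $n-t$ with $y$. It equals $\Bins_t(y)$ if $\gamma=0$, and $\Bdel_s(y)$ if $\delta=0$.

A code $\cC$ is $(\gamma,\delta,L)$-list-decodable if and only if $|\cC\cap\Lambda(y)|\le L$ for all $y\in\Sigma^{n-t+s}$. The condition is necessary because $y$ can be reached from every member of $\Lambda(y)$. For sufficiency, pad or truncate an arbitrary received word $y'$ to a word $y$ of length $n-t+s$. Suppose that $y'$ arises from $x$ by $t'\le t$ deletions and $s'\le s$ insertions. Then $x$ and $y'$ have a common subsequence of length $n-t'$, and truncation removes at most $t-t'$ symbols. Hence $x\in\Lambda(y)$.

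\subsection{Random codes}

All our lower bounds use the usual random coding argument, in the following form.

\begin{lemma}\label{lem:random}
Fix $\gamma\ge0$, $\delta\in[0,1)$ and $R>0$. Suppose that for each $n$ there is a probability distribution $\mu$ on $\Sigma^n$ with $\max_y\mu(\Lambda(y))=O(q^{-Rn}/\sqrt n)$.
\begin{enumerate}
\item[(i)] For each $\eps\in(0,R)$ and all large $n$, there is a $(\gamma,\delta,\lfloor(1+\gamma)/\eps\rfloor)$-list-decodable code of rate at least $R-\eps$.
\item[(ii)] Suppose also that $\max_x\mu(x)=O(q^{-(R+2c)n})$ for some $c>0$. Then for all large $n$ and all $n\le L\le q^{cn}$, there is a $(\gamma,\delta,L)$-list-decodable code of size $\Omega(L\sqrt n\,q^{Rn})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a constant $K$ so that $\beta=Kq^{-Rn}/\sqrt n$ bounds every $\mu(\Lambda(y))$. Let $M\ge16$ satisfy $M\max_x\mu(x)\le1$. Put each $x\in\Sigma^n$ into $\cC$ independently with probability $M\mu(x)$. The size of $\cC$ has mean $M$ and variance at most $M$, so $\Pr[|\cC|<M/2]\le1/4$ by Chebyshev's inequality.

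For each $y$, the expected number of $(L+1)$-element subsets of $\cC\cap\Lambda(y)$ is at most $(M\beta)^{L+1}/(L+1)!$. There are at most $q^{(1+\gamma)n}$ words $y$. Therefore a $(\gamma,\delta,L)$-list-decodable code of size at least $M/2$ exists whenever
\begin{equation}\label{eq:union}
q^{(1+\gamma)n}\Bigl(\frac{eM\beta}{L+1}\Bigr)^{L+1}\le\frac12.
\end{equation}

For (i), take $M=2q^{(R-\eps)n}$ and $L=\lfloor(1+\gamma)/\eps\rfloor$. For large $n$ we have $eM\beta\le q^{-\eps n}$. Every $x$ lies in some $\Lambda(y)$, so $M\mu(x)\le M\beta\le1$. Since $\eps(L+1)>1+\gamma$, the left side of~\eqref{eq:union} tends to zero.

For (ii), take $M=L/(eq^{1+\gamma}\beta)$. Then $M\max_x\mu(x)=O(\sqrt n\,q^{-cn})$, which is at most $1$ for large $n$. The left side of~\eqref{eq:union} is at most $q^{(1+\gamma)(n-L-1)}\le1/2$.
\end{proof}

\subsection{A random subsequence}

Both capacity proofs use the following process.

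\begin{definition}[The $p$-scan]
Let $p\in[0,1]$, and let $\star$ be a symbol outside $\Sigma$. The $p$-scan reads a string from left to right while holding a state $b\in\Sigma\cup\{\star\}$. It treats the next symbol $a$ as follows.
\begin{itemize}
\item If $a=b$, it keeps $a$.
\item If $a\ne b$, it tosses a fresh coin. With probability $p$ it keeps $a$ and changes the state to $a$. With probability $\pb$ it deletes $a$ and stays in state $b$.
\end{itemize}
The output is the string of kept symbols. We write $T_b(x)$ for the number of deletions on input $x$ from initial state $b$, and $T(x)=T_\star(x)$.
\end{definition}

\begin{lemma}\label{lem:law}
Let $p\in(0,1)$. On input $x$ and from state $\star$, the $p$-scan outputs each $y\preceq x$ with probability $p^{r(y)}\pb^{\,|x|-|y|}$. In particular, \eqref{eq:identity} holds, and for $0\le t\le|x|$,
\begin{equation}\label{eq:law}
\Pr[T(x)=t]=\pb^{\,t}\sum_{y\in\Bdel_t(x)}p^{r(y)}.
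\end{equation}
\end{lemma}

\begin{proof}
The state is always the last symbol kept, or $\star$ if none has been kept. Consider positions $i_1<\dots<i_k$ of $x$ that spell $y$, and put $i_{k+1}=|x|+1$. These can be exactly the kept positions if and only if, for each $1\le j\le k$, the symbol $y_j$ does not occur strictly between $i_j$ and $i_{j+1}$. Equivalently, $i_j$ is the last occurrence of $y_j$ before $i_{j+1}$. This describes the greedy embedding of $y$ from right to left, which exists and is unique for every $y\preceq x$.

So exactly one execution outputs $y$. In that execution, each deleted symbol contributes a factor $\pb$, and the first symbol of each run of $y$ contributes a factor $p$. The remaining symbols are kept without a coin toss.
\end{proof}

\section{Capacity of list-decoding from deletions}\label{sec:del}

Our goal in this section is the following theorem from the introduction.

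\thmdel*

We first study how the number of deletions in the scan depends on $p$. From this we derive the sphere-packing bound, and then the theorem.

\subsection{A differential inequality}

For a state $b$, a string $x$ and any integer $t$, let
\[
F_b(x,t)=\Pr[T_b(x)\ge t].
\]
This quantity is non-increasing in $t$, and it equals $1$ for $t\le0$. Conditioning on the first step gives, for every $a\in\Sigma$,
\begin{equation}\label{eq:rec}
F_b(ax,t)=p\,F_a(x,t)+\pb\,F_b\bigl(x,t-[a\ne b]\bigr).
\end{equation}
When $a=b$, this reduces to $F_b(bx,t)=F_b(x,t)$. By~\eqref{eq:rec}, each $F_b(x,t)$ is a polynomial in $p$.

An extra symbol at the front of the input may change the state and so prevent later deletions. The next lemma shows that, in distribution, it nevertheless cannot reduce their number.

\begin{lemma}\label{lem:mono}
For every state $b$, symbol $a\in\Sigma$, string $x$ and integer $t$,
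\[
F_b(ax,t)\ge F_b(x,t).
\]
\end{lemma}

\begin{proof}
We use induction on $|x|$, for all $a,b,t$ at once. If $x$ is empty then $T_b(x)=0$ and the claim is clear. If $a=b$ there is equality. So assume $a\ne b$, and write $x=cz$ with $c\in\Sigma$.

If $c=a$, then~\eqref{eq:rec} and the induction hypothesis give
\[
F_b(aaz,t)=pF_a(z,t)+\pb F_b(az,t-1)\ge pF_a(z,t)+\pb F_b(z,t-1)=F_b(az,t).
\]

If $c\ne a$, put $d=[c\ne b]$. Applying~\eqref{eq:rec} twice and regrouping,
\begin{align*}
F_b(acz,t)
&=p\bigl(pF_c(z,t)+\pb F_a(z,t-1)\bigr)+\pb\bigl(pF_c(z,t-1)+\pb F_b(z,t-1-d)\bigr)\\
&=p\bigl(pF_c(z,t)+\pb F_c(z,t-1)\bigr)+\pb\bigl(pF_a(z,t-1)+\pb F_b(z,t-1-d)\bigr)\\
&\ge pF_c(z,t)+\pb\bigl(pF_a(z,t-d)+\pb F_b(z,t-d-1)\bigr)\\
&=pF_c(z,t)+\pb F_b(az,t-d)\\
&\ge pF_c(z,t)+\pb F_b(z,t-d)\\
&=F_b(cz,t).
\end{align*}
The first inequality uses monotonicity in the threshold and $d\le1$. The second is the induction hypothesis.
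\end{proof}

The following inequality is the central step of the converse.

\begin{lemma}\label{lem:diff}
For every state $b$, string $x$, integer $t\ge0$ and $p\in(0,1)$,
\[
-p\pb\,\frac{d}{dp}F_b(x,t)\le t\,\Pr[T_b(x)=t].
\]
\end{lemma}

\begin{proof}
Let a prime denote the derivative in $p$, and set
\[
\Delta_b(x,t)=t\Pr[T_b(x)=t]+p\pb\,F'_b(x,t).
\]
We show that $\Delta_b(x,t)\ge0$ by induction on $|x|$, for all $b$ and $t$ at once. If $t=0$ or $x$ is empty, then $\Delta_b(x,t)=0$. So let $t\ge1$ and $x=az$. If $a=b$, then $\Delta_b(x,t)=\Delta_b(z,t)\ge0$.

Suppose that $a\ne b$. Conditioning on the first step, and differentiating~\eqref{eq:rec}, we obtain
\begin{align*}
\Pr[T_b(az)=t]&=p\Pr[T_a(z)=t]+\pb\Pr[T_b(z)=t-1],\\
F'_b(az,t)&=pF'_a(z,t)+\pb F'_b(z,t-1)+F_a(z,t)-F_b(z,t-1).
\end{align*}
Hence $\Delta_b(az,t)=p\Delta_a(z,t)+\pb\Delta_b(z,t-1)+\pb\,Q$, where
\[
Q=\Pr[T_b(z)=t-1]+pF_a(z,t)-pF_b(z,t-1).
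\]
Substituting $\Pr[T_b(z)=t-1]=F_b(z,t-1)-F_b(z,t)$ and using~\eqref{eq:rec} gives
\[
Q=pF_a(z,t)+\pb F_b(z,t-1)-F_b(z,t)=F_b(az,t)-F_b(z,t).
\]
Thus $Q\ge0$ by Lemma~\ref{lem:mono}. The terms $\Delta_a(z,t)$ and $\Delta_b(z,t-1)$ are non-negative by induction.
\end{proof}

\subsection{The sphere-packing bound}

For a non-empty string $y$ define the weight
\[
w_t(y)=\binom{r(y)+t-1}{t}^{-1}.
\]
We now prove~\eqref{eq:cover-intro}, which says that every deletion ball has weight at least one.

\begin{lemma}\label{lem:cover}
For $1\le t<n$ and every $x\in\Sigma^n$, we have $\sum_{y\in\Bdel_t(x)}w_t(y)\ge1$.
\end{lemma}

\begin{proof}
From state $\star$, the scan deletes every symbol when $p=0$ and no symbol when $p=1$. So the polynomial $F_\star(x,t)$ equals $1$ at $p=0$ and $0$ at $p=1$. By Lemma~\ref{lem:diff} and~\eqref{eq:law},
\[
1=-\int_0^1F'_\star(x,t)\,dp
\le\int_0^1\frac{t\Pr[T(x)=t]}{p\pb}\,dp
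=\sum_{y\in\Bdel_t(x)}t\int_0^1p^{r(y)-1}(1-p)^{t-1}\,dp.
\]
Each $y$ in the sum is non-empty because $t<n$. For integers $r,t\ge1$, the beta integral gives
\[
t\int_0^1p^{r-1}(1-p)^{t-1}\,dp=\frac{(r-1)!\,t!}{(r+t-1)!}=\binom{r+t-1}{t}^{-1}.\qedhere
\]
\end{proof}

Equality holds whenever every run of $x$ is longer than $t$. In that case $\Bdel_t(x)$ consists of $\binom{r(x)+t-1}{t}$ strings, each with $r(x)$ runs.

\thmpack*

\begin{proof}
Let $W(n,t)=\sum_{y\in\Sigma^{n-t}}w_t(y)$. Summing Lemma~\ref{lem:cover} over the code gives
\[
|\cC|\le\sum_{x\in\cC}\ \sum_{y\in\Bdel_t(x)}w_t(y)=\sum_{y\in\Sigma^{n-t}}w_t(y)\,|\cC\cap\Bins_t(y)|\le L\cdot W(n,t).
\]
By~\eqref{eq:runs} and the identity $\binom{n-1}{t}\binom{n-1-t}{j}=\binom{n-1}{j+t}\binom{j+t}{t}$,
\begin{equation}\label{eq:W}
W(n,t)=q\sum_{j=0}^{n-1-t}\frac{\binom{n-1-t}{j}(q-1)^j}{\binom{j+t}{t}}
=\frac{q\sum_{i=t}^{n-1}\binom{n-1}{i}(q-1)^i}{\binom{n-1}{t}(q-1)^t}
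\le\frac{q^n}{\binom{n-1}{t}(q-1)^t}.
\end{equation}
The last step is the binomial theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:del}]
Let $R=1-h_q(\delta)$ and $t=\lfloor\delta n\rfloor$. Theorem~\ref{thm:pack} and~\eqref{eq:stirling}, with $m=n-1$, give $\Adel(n,\delta,L)=O(L\sqrt n\,q^{Rn})$ for all $L\ge1$. Hence $\Cdel(\delta)\le R$.

For the lower bounds, let $\mu$ be uniform on $\Sigma^n$. By Lemma~\ref{lem:ball} and~\eqref{eq:stirling},
\[
\mu(\Lambda(y))=q^{-n}V(n,t)=O(q^{-Rn}/\sqrt n).
\]
Also $\mu(x)=q^{-(R+2c)n}$ with $c=h_q(\delta)/2$. Both parts of Lemma~\ref{lem:random} therefore apply with $\gamma=0$. Part (i) gives $\Cdel(\delta)\ge R$ and (a). Part (ii) gives the lower bound in (c).
\end{proof}

\begin{remark}[Covering codes]\label{rem:cover}
\normalfont
A set $S\subseteq\Sigma^{n-t}$ is a \emph{$t$-deletion covering code} if it meets $\Bdel_t(x)$ for every $x\in\Sigma^n$. Lemma~\ref{lem:ball} forces $|S|\ge q^n/V(n,t)$; see~\cite{LRSY21}. For the other direction, write $W=W(n,t)$ and draw $m>Wn\ln q$ independent strings from the distribution $w_t/W$. By Lemma~\ref{lem:cover}, a given $x$ is left uncovered with probability at most $e^{-m/W}<q^{-n}$, so some outcome covers all $x$. For $t=\lfloor\delta n\rfloor$ and $0<\delta<1-1/q$, the two bounds differ by a factor $O(n)$. The smallest covering code thus has size $q^{(1-h_q(\delta))n+O(\log n)}$.
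\end{remark}

\section{Capacity of list-decoding from insertions}\label{sec:ins}

We turn to insertions, where the statement to be proved is the following.

\thmins*

For $p\in(0,1)$, define a distribution on $\Sigma^n$ by
\[
\mu_p(x)=\frac{p^{r(x)}}{Z},\qquad Z=qp\bigl(1+(q-1)p\bigr)^{n-1}.
\]
The normalization follows from~\eqref{eq:runs}. This is the law of a symmetric Markov chain that repeats its last symbol with probability $1/(1+(q-1)p)$. For $q=2$ it is the source used in~\cite{CDR26}.

We now run the scan on the \emph{received} word. For $y\in\Sigma^{n+s}$, equation~\eqref{eq:law} gives the exact formula
\begin{equation}\label{eq:exact}
\mu_p(\Bdel_s(y))=\frac{\Pr[T(y)=s]}{Z\,\pb^{\,s}}.
\end{equation}
Bounding the numerator by $1$ would already give the capacity. To obtain the code size up to a constant factor, we need the following estimate.

\begin{lemma}\label{lem:anti}
For each $p\in(0,1)$ there is a constant $K_p$ such that $\Pr[T(y)=s]\le K_p/\sqrt s$ for every string $y$ and every integer $s\ge1$.
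\end{lemma}

\begin{proof}
Let $m=|y|$. Take independent bits $\xi_0,\dots,\xi_{m+1}$, each equal to $1$ with probability $p$, and realize the scan as follows. If $\xi_i=1$, keep $y_i$ and set the state to $y_i$. If $\xi_i=0$, leave the state unchanged, and delete $y_i$ exactly when it differs from the state. The scan does not use $\xi_0$ or $\xi_{m+1}$.

Suppose first that $r(y)\le ps/2$. Within a run of $y$, nothing is deleted from the first position with $\xi_i=1$ onward. So $T(y)$ is stochastically dominated by a sum of $r(y)$ independent geometric variables, each with mean $\pb/p$ and variance $\pb/p^2$. This sum has mean at most $s/2$ and variance at most $s/(2p)$. Chebyshev's inequality gives $\Pr[T(y)\ge s]\le2/(ps)$, which suffices.

Now suppose that $r(y)>ps/2$. Among the positions at which a run of $y$ begins, let $J$ consist of those in a most frequent residue class modulo $3$. Then $|J|\ge ps/6$. Call $i\in J$ \emph{active} if $\xi_{i-1}=\xi_{i+1}=1$. The pairs $\{i-1,i+1\}$ for $i\in J$ are disjoint from each other and from $J$. Hence the number $N$ of active positions has distribution $\mathrm{Bin}(|J|,p^2)$.

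Reveal the bits outside $J$, and then the bits at inactive positions of $J$. The bits at active positions remain independent, with their original law. At an active position $i$, the incoming state is $y_{i-1}$, or $\star$ if $i=1$. It differs from $y_i$, so $y_i$ is deleted exactly when $\xi_i=0$. The bit $\xi_i$ has no other effect, since position $i+1$, if it exists, is kept and resets the state. Conditionally, then, $T(y)$ is a constant plus a $\mathrm{Bin}(N,\pb)$ variable.

The largest atom of $\mathrm{Bin}(N,\pb)$ is at most $K'/\sqrt{N+1}$, where $K'$ depends only on $p$. Also
\[
\E\Bigl[\frac1{N+1}\Bigr]=\frac{1-(1-p^2)^{|J|+1}}{(|J|+1)p^2}\le\frac6{p^3s}.
\]
By Jensen's inequality, $\Pr[T(y)=s]\le K'\,\E[(N+1)^{-1/2}]\le K'\sqrt{6/(p^3s)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ins}]
Let $R=(1+\gamma)\bigl(1-h_q(\frac\gamma{1+\gamma})\bigr)$ and $s=\lfloor\gamma n\rfloor$. Note that $\frac\gamma{1+\gamma}<1-\frac1q$, so $R>0$.

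The upper bound is the argument of~\cite{HSS18}. For a $(\gamma,0,L)$-list-decodable code $\cC$, count the pairs $(x,y)$ with $x\in\cC$ and $y\in\Bins_s(x)$. Lemma~\ref{lem:ball} gives $|\cC|\,V(n+s,s)\le Lq^{n+s}$. By~\eqref{eq:stirling}, $|\cC|=O(L\sqrt n\,q^{Rn})$, and so $\Cins(\gamma)\le R$.

For the lower bounds, choose
\begin{equation}\label{eq:p}
p=\frac{q-1-\gamma}{(q-1)(1+\gamma)}\in(0,1).
\end{equation}
Then $\pb=\frac{q\gamma}{(q-1)(1+\gamma)}$ and $1+(q-1)p=\frac q{1+\gamma}$. Consequently
\begin{equation}\label{eq:Z}
\bigl(1+(q-1)p\bigr)\pb^{\,\gamma}=\frac{q^{1+\gamma}\gamma^\gamma}{(q-1)^\gamma(1+\gamma)^{1+\gamma}}=q^R,
\qquad\text{and so}\qquad Z\,\pb^{\,s}=\Theta(q^{Rn}).
\end{equation}
By~\eqref{eq:exact} and Lemma~\ref{lem:anti}, $\mu_p(\Lambda(y))=O(q^{-Rn}/\sqrt n)$ uniformly in $y$. Moreover,
\[
\max_x\mu_p(x)=\frac pZ=O\bigl(\pb^{\,\gamma n}q^{-Rn}\bigr)=O\bigl(q^{-(R+2c)n}\bigr),\qquad\text{where } c=\frac\gamma2\log_q\frac1{\pb}>0.
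\]
Apply Lemma~\ref{lem:random} with $\delta=0$. Part (i) gives $\Cins(\gamma)\ge R$ and (a). Part (ii) gives the lower bound in (c).
\end{proof}

\section{List-decoding from insertions and deletions together}\label{sec:mixed}

It remains to prove the bounds for mixed errors.

\thmmixed*

\begin{proof}
The hypothesis implies $\gamma<q-1$ and $\delta<\theta<1-1/q$. Let $s=\lfloor\gamma n\rfloor$ and $t=\lfloor\delta n\rfloor$.

For the lower bound, put $R=\Cins(\gamma)-h_q(\delta)=\Cins(\gamma)+\Cdel(\delta)-1$. We may assume $R>0$. Take $p$ as in~\eqref{eq:p}. Since $z\preceq x$ implies $p^{r(x)}\le p^{r(z)}$, Lemma~\ref{lem:ball} and~\eqref{eq:law} give
\[
\mu_p(\Lambda(y))\le\frac1Z\sum_{z\in\Bdel_s(y)}\ \sum_{x\in\Bins_t(z)}p^{r(x)}
\le\frac{V(n,t)}Z\sum_{z\in\Bdel_s(y)}p^{r(z)}
\le\frac{V(n,t)}{Z\,\pb^{\,s}}.
\]
By~\eqref{eq:stirling} and~\eqref{eq:Z}, the right side is $O(q^{-Rn}/\sqrt n)$. Lemma~\ref{lem:random}(i) now shows that $C(\gamma,\delta)\ge R$.

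For the upper bound, we delete from one part of the codeword and insert into the other. Time-sharing of this kind also appears in~\cite{GHS21,HS22}. Let $n_1=\lfloor\delta n/\theta\rfloor$ and $n_2=n-n_1$. For large $n$ we have $1\le t<n_1<n$. The definition of $\theta$ gives
\begin{equation}\label{eq:split}
t=\theta n_1+O(1)\qquad\text{and}\qquad s=\theta(n_2+s)+O(1).
\end{equation}
Write each $y\in\Sigma^{n-t+s}$ as $y'y''$ with $|y'|=n_1-t$, and give it weight $w_t(y')/V(n_2+s,s)$.

Let $x=x'x''\in\Sigma^n$ with $|x'|=n_1$. If $y'\in\Bdel_t(x')$ and $y''\in\Bins_s(x'')$, then $y'x''$ is a common subsequence of $x$ and $y'y''$ of length $n-t$. So $x\in\Lambda(y'y'')$. By Lemmas~\ref{lem:ball} and~\ref{lem:cover}, the words $y$ with $x\in\Lambda(y)$ therefore have total weight at least $1$. Summing over a $(\gamma,\delta,L)$-list-decodable code $\cC$, and using~\eqref{eq:W}, \eqref{eq:stirling} and~\eqref{eq:split}, we obtain
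\[
|\cC|\le L\cdot W(n_1,t)\cdot\frac{q^{n_2+s}}{V(n_2+s,s)}=O\bigl(L\,n\,q^{(1+\gamma)(1-h_q(\theta))n}\bigr).
\]
For $L$ polynomial in $n$, this is the claimed bound on the rate.
\end{proof}

\end{document}
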